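\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\tv}{\mathbb{TV}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
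\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Toric fibers, mutations, and Calabi--Yau pencils]{Flat Families with a Toric Fiber,\\ Mutations, and Calabi--Yau Pencils}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ilten showed that mutations of Laurent polynomials produce deformations of toric varieties. We prove, in every dimension, that deformations produce mutations. A $\QQ$-Gorenstein deformation of a toric Fano variety to a terminal Fano variety $X$ yields a Laurent polynomial which is determined by its Newton polytope and its mutations. If the general anticanonical divisor of $X$ has canonical singularities, this polynomial extends to a proper Calabi--Yau fibration. If $X$ is smooth, its period is the regularized quantum period of $X$. The polytope need not be reflexive.
\end{abstract}

\keywords{toric degenerations; mutations; Landau--Ginzburg models; arc spaces}
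\subjclass[2020]{14J33; 14J45; 14M25; 14E18}
\maketitle

\section{Introduction}

Let $N$ be a lattice of rank $n\geq2$ with dual $M$, and let $\omega$ be an invariant volume form on the torus $T=\spec\CC[N]$. We write $\Delta(f)$ for the Newton polytope of $f\in\CC[N]$ and $\ct(f)$ for its constant term. We call $f$ \emph{normalized} if its coefficient at each vertex of $\Delta(f)$ is $1$.

\begin{Definition}[{cf.~\cite{ilten,acgk,corti}}]
A \emph{mutation datum} is a pair $(w,g)$, where $w\in M$ is non-zero, not necessarily primitive, and $g\in\CC[N\cap w^\perp]$ is irreducible and normalized. A Laurent polynomial \emph{admits} $(w,g)$ if the substitution $x^v\mapsto x^vg^{w(v)}$ takes it to a Laurent polynomial. We denote by $U(f)$ the ring of Laurent polynomials which admit every mutation datum that $f$ admits.
\end{Definition}

Thus $\CC[f]\subset U(f)$, and the more mutations $f$ has, the smaller $U(f)$ is.

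\begin{Example}\label{ex:p114}
Consider
\[
f_c=x_2+\frac{c}{x_2}+\frac{(1+x_1)^2}{x_1x_2^2}.
\]
This admits $((0,1),1+x_1)$ only for $c=0$. Its general fiber has genus two for $c\neq0$ and genus one for $c=0$. The face fan of $\Delta(f_c)$ defines $\PP(1,1,4)$, which deforms to $\PP^2$, and $f_0$ is a mirror of $\PP^2$.
\end{Example}

Let $\Delta\subset N_\QQ$ be a \emph{Fano polytope}, that is, a lattice polytope with primitive vertices and the origin in its interior. Let $\tv(\Delta)$ be the toric variety of its face fan. Ilten \cite{ilten} proved that a mutation of $f$ gives a deformation of $\tv(\Delta(f))$. The program of classifying Fano varieties by Laurent polynomials \cite{ccggk,ckpt} needs the opposite implication: a deformation of $\tv(\Delta)$ with mild general fiber should force $\Delta$ to support a polynomial as special as $f_0$. We prove this.

\begin{Theorem}\label{thm:main}
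Let $\pi\colon\cX\to C$ be a flat projective family over a smooth curve, with $K_\cX$ $\QQ$-Cartier and $\pi^{-1}(0)=\tv(\Delta)$. Assume that the general fiber $X$ has terminal singularities. Then there is a Laurent polynomial $f$ with $\Delta(f)=\Delta$ and $\ct(f)=0$, whose coefficients are non-negative integers, binomial along each edge, and which has the following properties.
\begin{enumerate}
\item[(a)] $f$ is the only normalized element of $U(f)$ with Newton polytope $\Delta$ and constant term zero.
\item[(b)] Suppose that a general member of $|-K_X|$ has canonical singularities. Then $U(f)=\CC[f]$. Moreover, $T$ is open in a normal projective variety $Y$ on which $f$ extends to a morphism $Y\to\PP^1$, with
\[
\dv(\omega)=-f^{-1}(\infty)_{\mathrm{red}}.
\]
The general fiber of this morphism is connected, with canonical singularities and trivial canonical sheaf.
\item[(c)] If $X$ is smooth, then $\sum_{k\geq0}\ct(f^k)t^k$ is the regularized quantum period
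\[
1+\sum_{k\geq2}k!\sum_{-K_X\cdot\beta=k}\big\langle\psi^{k-2}[\mathrm{pt}]\big\rangle_{0,1,\beta}\,t^k.
\]
\end{enumerate}
\end{Theorem}

For smooth $X$, the hypothesis of (b) holds if $|-K_X|$ is free, and always if $n\leq4$ \cite{shokurov,kawamata}. In these cases \emph{every} $\QQ$-Gorenstein degeneration of $X$ to a toric Fano variety gives a toric Landau--Ginzburg model in the sense of Przyjalkowski \cite{prz13}, provided that the compactification is allowed canonical singularities. Kasprzyk and Przyjalkowski \cite[Section~5]{kp} ask whether mirrors attached to toric degenerations satisfy this Calabi--Yau condition, and pose the problem of compactifying them when $\Delta$ is not reflexive. Part (a) is the criterion proposed in \cite[Section~2]{ckpt} to characterize rigid maximally mutable polynomials; see Remark~\ref{rem:rigid}.

Statements of type (a) and (b) were known for special classes, such as del Pezzo surfaces, the reflexive mirrors of Fano threefolds, and standard mirrors of complete intersections; see \cite{ckpt,prz17,kp}. A polynomial with Newton polytope $\Delta$ and property (c) alone is provided by the symplectic results of Galkin--Mikhalkin \cite{gm} and Tonkonog \cite{tonkonog}. We prove (c) in order to have all three properties for the same polynomial. For work in Ilten's direction, from polynomials to deformations, see \cite{chp,filip}.

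We obtain $Y$ from a mirror algebra of the anticanonical cone over the total space $\cX$. Such algebras, with bases indexed by log canonical places, are due to Gross--Siebert \cite{gs} and Keel--Yu \cite{ky}. Budur \cite{budur} recently constructed mirrors from loops. Degenerating the algebra to a face ring is an idea from these works, and the principle that a smooth anticanonical divisor corresponds to a proper potential appears in \cite{cps}. We need a version for singular varieties which specializes in families. Section~\ref{sec:discs} builds one, using Drinfeld's finite models of arc spaces \cite{drinfeld} and a fusion product like that of \cite{mv}. Section~\ref{sec:ring} contains the main point: specialization to the toric fiber embeds this algebra as a normal subring of a Laurent polynomial ring, and the volume form has no zeros on its spectrum. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:proof}, and Section~\ref{sec:remarks} discusses its scope.

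We work over $\CC$ and follow \cite{km,kollar} for singularities of pairs. We freely replace $C$ by \'etale neighborhoods of $0$. In particular, $C$ is affine, with an \'etale coordinate $t$ vanishing only at $0$. We may also assume that $\cX$ is klt, that $-K_\cX$ is ample, and that $\cX\setminus\pi^{-1}(0)$ is terminal.

\section{Families of discs}\label{sec:discs}

\subsection*{The cone and its places}
Set
\[
\cZ=\spec\bigoplus_{j\geq0}H^0(\cX,-jK_\cX).
\]
The sheaves $\cO(-jK_\cX)$ are Cohen--Macaulay \cite[Corollary~5.25]{km} and have no higher cohomology. Hence $\{t=0\}\subset\cZ$ is the Gorenstein toric variety $Z_0$ of the cone $\sigma\subset(N\oplus\ZZ)_\QQ$ over $\Delta\times\{1\}$. Let $o$ be its vertex.

The character $(0,1)\in M\oplus\ZZ$ cuts out the toric boundary of $Z_0$. Lift it to an element $z\in\cO(\cZ)$ of degree one, and let $\cD\subset\cX$ be the corresponding anticanonical divisor. In case (b), we choose the lift so that the general fiber of $\cD$ has canonical singularities. A top form on $\cX$ with divisor $-\cD$, wedged with $dz$, gives a generator $\Omega$ of the canonical sheaf of $\cZ$. By inversion of adjunction \cite{kawakita}, the pair $(\cZ,\{tz=0\})$ is log canonical after shrinking $C$. The complement of $\{tz=0\}$ is terminal.

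For a prime divisor $E$ over $\cZ$, put $A(E)=1+\ord_E(\Omega/tz)$. A \emph{place} is a valuation $p=j\ord_E$ with $j\in\ZZ_{\geq0}$ and $A(E)=0$. Its \emph{bidegree} is $(k,d)=(p(z),p(t))$. Each bidegree contains finitely many places. Places are invariant under the grading action of $\CC^*$. After shrinking $C$, all their centers therefore contain $o$.

By invariance, a place $p$ amounts to a place $\bar p$ of the pair $(\cX,\cD+\pi^{-1}(0))$ together with an integer $k\geq\bar p(\cD)$. Let $\gamma$ be the place with $\bar\gamma=0$ and $k=1$, so that $\gamma(g)=\deg g$ for homogeneous $g$. We write $p+\gamma$ for the place obtained from $p$ by increasing $k$ by one. If $d=0$, then $\bar p(\cD)$ is the log discrepancy of $\bar p$ over $\cX$. Since $X$ is terminal, the only places of bidegree $(1,0)$ are $\gamma$ and the valuations $\fd_i$ of the components of $\{z=0\}$.

Choose homogeneous generators $t,\xi_1,\ldots,\xi_{n+1},\eta_1,\eta_2,\ldots$ of $\cO(\cZ)$ such that the $\xi_i$ and $\eta_j$ restrict to characters on $Z_0$, with the $\xi_i$ giving a basis of $M\oplus\ZZ$. For each $j$ there is a homogeneous relation
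\[
G_j=\eta_j\xi^{\alpha_j}-\xi^{\beta_j}-tH_j(t,\xi,\eta)=0.
\]
Then $\delta=\det(\partial G/\partial\eta)$ restricts to a character on $Z_0$. The functions $\xi_i,t$ are \'etale coordinates on $\{\delta\neq0\}$, and the derivations $\delta\,\partial/\partial\xi_i$ and $\delta\,\partial/\partial t$ preserve $\cO(\cZ)$. Define $J$ by $d\xi_1\wedge\cdots\wedge d\xi_{n+1}\wedge dt=J\Omega$. It divides a power of $\delta$.

We will work on the family
\[
\cV=\{t=\lambda\tau\}\subset\cZ\times\Af^1_\tau\times\Af^1_\lambda\longrightarrow\Af^1_\lambda,\qquad b=\tau z,\qquad \xi_{n+2}=\tau.
\]
Over $\lambda\neq0$ it is trivial with fiber $V_\lambda\cong\cZ$, while $V_0=Z_0\times\Af^1$. On each fiber, $d\xi_1\wedge\cdots\wedge d\xi_{n+2}/J$ generates the canonical sheaf, and we define $A(E)$ and places using the boundary $\{b=0\}$. The places of $V_0$ are the lattice points $(v,k,d)$ of $\sigma\times\QQ_{\geq0}$.

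\subsection*{Discs}
A \emph{disc} over a $\CC$-algebra $\Lambda$ consists of an element $\lambda\in\Lambda$, monic polynomials $q,q'\in\Lambda[s]$, and a point $u$ of $\cV$ over $\lambda$ with values in
\[
\cO_Q=\varprojlim\Lambda[s]/Q^j,\qquad Q=qq',
\]
such that $b(u)\in q\,\cO_Q^*$ and $\delta(u)\in q'\cO_Q^*$. Using $Q$-adic digits as coordinates, we see that discs form a scheme $\cA$. Its pieces with fixed $\deg q$ and $\deg q'$ are affine, and finiteness statements refer to these pieces. By Weierstrass preparation, $q$ and $q'$ deform uniquely along with $u$ over a complete local ring.

\begin{Lemma}\label{lem:model}
For $m\geq3$, the group $Q^m\cO_Q^{n+2}$ acts freely on $\cA$, fixing $\lambda,q,q'$ and translating $\xi(u)$. The quotient $S_m$ is of finite type, and $\cA\cong S_m\times\Af^\infty$.
\end{Lemma}

\begin{proof}
For $\mu\in Q^m\cO_Q^{n+2}$ and $g\in\cO(\cV)$, set
\[
g(u+\mu)=\sum_\alpha(\partial_\xi^\alpha g)(u)\,\mu^\alpha/\alpha!.
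\]
For $\alpha\neq0$ the function $\delta^{2|\alpha|-1}\partial_\xi^\alpha g$ is regular, so the corresponding term is divisible by $Q^{|\alpha|+1}$. The series therefore defines a disc congruent to $u$ modulo $Q^2$. This gives the action. The quotient is the closed subscheme on which each $\xi_i(u)$ is a polynomial of degree less than $m\deg Q$.

On this subscheme write $\eta(u)=\bar\eta+Q^3\eta'$, with $\bar\eta$ polynomial of degree less than $3\deg Q$. Expanding $G(u)=0$ and multiplying by the adjugate of $\partial G/\partial\eta$ gives
\[
\delta(\xi,\bar\eta)\,Q^3\eta'=P_0+Q^6P_1(\eta'),
\]
where $P_0$ and the coefficients of the polynomial $P_1$ are polynomials in $\lambda,\xi,\bar\eta,Q$. Here $\delta(\xi,\bar\eta)$ is $q'$ times a unit. Recursively, each digit of $\eta'$ is a polynomial in $\lambda$, the coefficients of $q,q',\xi,\bar\eta$, and the inverse of one resultant.
\end{proof}

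A \emph{cycle} on $\cA$ will mean the pullback of a cycle on some $S_m$. The number $\nu_J$ of zeros of $J(u)$ is locally constant. Indeed, write $JJ'=\delta^j$; the numbers of zeros of $J(u)$ and $J'(u)$ are upper semicontinuous with constant sum. We normalize dimensions in $S_m$ by adding
\[
\nu_J+\deg q-(n+2)m\deg Q.
\]
The resulting dimension of a cycle is independent of $m$.

\begin{Lemma}\label{lem:dim}
Let $q=\prod(s-a_i)^{k_i}$ with the $a_i$ distinct. The fiber of $\cA$ over $(\lambda,q)$ has dimension at most $0$. Its components of dimension $0$ are indexed by places $p_i$ of $V_\lambda$ with $p_i(b)=k_i$, together with a finite multiset of components of $\{\delta=0\}\setminus\{b=0\}$. The generic disc of such a component has valuation $p_i$ at $a_i$. At the other roots of $q'$, it crosses the chosen divisors transversally at general points.
\end{Lemma}

\begin{proof}
Take a log resolution of $(V_\lambda,\{b\delta=0\})$ which is an isomorphism where $b\delta\neq0$, and let $E_j$ be the divisors over $\{b\delta=0\}$. A disc is a collection of arcs, one at each root of $Q$. Stratify arcs by their contact orders $c_j$ with the $E_j$ and by the stratum on which they are centered. This divides each piece of the fiber into finitely many irreducible strata.

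Arcs of a given type have codimension $\sum c_j$ on the resolution. The map $\xi$ is finite-to-one on them, with Jacobian of constant order. By the change of variables formula \cite{dl,elm}, their image among the arcs of $\Af^{n+2}$ has codimension
\[
\sum c_j\big(1+\ord_{E_j}(d\xi_1\wedge\cdots\wedge d\xi_{n+2})\big)=\sum c_j\big(A(E_j)+\ord_{E_j}(Jb)\big).
\]
Now compute in $S_m$ for large $m$. A root of $q$ contributes $-\sum c_jA(E_j)$ to the normalized dimension. This is at most $0$, with equality exactly for places. Any other root can move, so it contributes $1-\sum c_jA(E_j)$. Since $V_\lambda\setminus\{b=0\}$ is terminal, this too is at most $0$, with equality exactly for a transversal crossing of a divisor of $V_\lambda$.
\end{proof}

We call the roots of the second kind \emph{free}. For a place $r\neq0$, let $[r]$ be the component with $r$ at $s=0$ and no free roots. On $V_0$ there are no free roots, because $\delta$ is a character there.

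\subsection*{Collisions}
Let $p_1,\ldots,p_l$ be non-zero places of $\cZ$. Pull $\cA$ back to $B=\Af^1_\lambda\times\Af^l$ by setting $q=\prod(s-a_i)^{p_i(b)}$. Over the open set where $\lambda\neq0$ and the $a_i$ are distinct, take all the components of Lemma~\ref{lem:dim} with $p_i$ at $a_i$, allowing arbitrary free roots. Let $\Theta(p_1,\ldots,p_l)$ be the closure of their union, viewed as a reduced cycle.

This cycle has pure dimension $\dim B$. By Lemma~\ref{lem:dim}, it meets the preimage of any smooth subvariety of $B$ properly. Its restriction to that subvariety is therefore an effective cycle, supported on the whole set-theoretic intersection, all of whose components dominate the subvariety. Restriction is transitive \cite[Chapters~6 and~7]{fulton}.

Let $c(p,p';r)$ be the multiplicity of $[r]$ in the restriction of $\Theta(p,p')$ to $\lambda=1$, $a=0$. For a place $r$ of $V_0$, let $n(p;r)$ be the multiplicity of $[r]$ in the restriction of $\Theta(p)$ to $\lambda=0$, $a=0$.

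\begin{Theorem}\label{thm:ring}
The rule $\theta_p\theta_{p'}=\sum_rc(p,p';r)\theta_r$ makes $R=\bigoplus_p\CC\theta_p$ a bigraded commutative ring with unit $\theta_0$. The map
\[
\spe\colon R\to\CC[N][y,h],\qquad\theta_p\mapsto\sum_{r=(v,k,d)}n(p;r)\,x^vy^kh^d,\qquad\theta_0\mapsto1,
\]
is a homomorphism of bigraded rings. The coefficients of $\spe(\theta_{p_1}\cdots\theta_{p_l})$ are the multiplicities in the restriction of $\Theta(p_1,\ldots,p_l)$ to the origin of $B$.
\end{Theorem}

\begin{proof}
Like $\nu_J$, the numbers of zeros of $z(u)$ and $\tau(u)$ are locally constant. So bidegrees are respected and the sums are finite.

Where $Q$ splits into coprime factors, the Chinese remainder theorem identifies $\cA$, \'etale locally, with a product of copies of $\cA$ over $\Af^1_\lambda$. The cycles $\Theta$ split accordingly. For $\lambda\neq0$, a factor with at most one marked point is a constant family of cycles, by translation of $s$ and rescaling of $\tau$. It thus restricts with multiplicity one. Hence multiplicities in a collision do not depend on the other roots, whether marked or free. Checking at a general point of $\{a_1=a_2\}$, we obtain
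\begin{equation}\label{eq:collide}
\Theta(p_1,p_2,p_3,\ldots,p_l)|_{a_1=a_2}=\sum_rc(p_1,p_2;r)\,\Theta(r,p_3,\ldots,p_l).
\end{equation}
Transitivity of restriction now gives associativity and the last assertion.

For places $r,r'$ of $V_0$, consider the discs $(s-a_1)^r(s-a_2)^{r'}e$. Here $r,r'$ are viewed as cocharacters, and $e$ is any $\cO_Q$-point of the big torus. These discs form a closed subscheme $\Theta_0(r,r')$, cut out by divisibility conditions on characters. It is smooth over the $(a_1,a_2)$-plane, with fiber $[r+r']$ over the origin. The product decomposition gives
\[
\Theta(p,p')|_{\lambda=0}=\sum n(p;r)\,n(p';r')\,\Theta_0(r,r').
\]
Restricting to $a=0$ and comparing with \eqref{eq:collide} shows that $\spe$ is multiplicative.
\end{proof}

The next lemma is our tool for deciding which multiplicities are non-zero.

\begin{Lemma}\label{lem:support}
\leavevmode
\begin{enumerate}
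\item[(i)] Let $g\in\cO(\cZ)$. If $c(p,p';r)>0$, then $r(g)\geq p(g)+p'(g)$. If $n(p;r)>0$, then $r(g|_{Z_0})\geq p(g)$.
\item[(ii)] Let $u_r$ be the generic disc of $[r]$, defined over a field $\kappa$, and let $u\in\cV(\kappa[[\epsilon,s]])$ reduce to $u_r$ modulo $\epsilon$. If $\lambda=1$ and $b(u)$ is $s^j(s-\epsilon)^{j'}$ times a unit with $j,j'>0$, then the orders of vanishing along $s$ and $s-\epsilon$ define places $p,p'$ with $c(p,p';r)>0$. If $\lambda=\epsilon$ and $b(u)$ is $s^j$ times a unit, then the order along $s$ defines a place $p$ with $n(p;r)>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (i) holds because divisibility of $g(u)$ by $\prod(s-a_i)^{p_i(g)}$ is a closed condition.

In (ii), $u$ is a disc over $\kappa[[\epsilon]]$ lying over a line in $B$ with coordinate $\epsilon$. In the finite model over this line, the closure of its generic point strictly contains $[r]$. By Lemma~\ref{lem:dim} this closure has dimension exactly one, so it is a component $\Theta'$ of the restriction of some $\Theta$. The divisor $[r]$ still has height one in $\Theta'$ after multiplying by $\Af^\infty$. Hence the generic point of $u$ is the generic point of $\Theta'\times\Af^\infty$, and its valuations are the places labelling $\Theta'$.
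\end{proof}

\section{The ring of a degeneration}\label{sec:ring}

We first determine some elements of the image of $\spe$. By Lemma~\ref{lem:support}(i), $\spe(\theta_\gamma)$ is a multiple of $y$. Write $\spe(\theta_{\fd_i})=y\vartheta_i$ and $F=\sum_i\vartheta_i$. These polynomials have non-negative integer coefficients and are supported in $\Delta$. The polynomial of Theorem~\ref{thm:main} will be
\[
f=F-\ct(F).
\]

\begin{Lemma}\label{lem:monomials}
The image of $\spe$ contains $h$. For every lattice point $(v,k)\in\sigma$, it contains $x^vy^kh^d$ for large $d$.
\end{Lemma}

\begin{proof}
Let $r=(v,k,d)$, and write $u_r=(u_0,\tau(s))$ with $u_0$ an arc in $Z_0$. The order $j$ of $\delta(u_0)$ does not depend on $d$. For $d>2j+k$, the formula
\[
g(u)=\sum_i(\partial_t^ig)(u_0)\,(\epsilon\tau(s))^i/i!,\qquad g\in\cO(\cZ),
\]
defines a deformation with $\lambda=\epsilon$ and $g(u)\equiv g(u_0)$ modulo $s^{d-j}$. Lemma~\ref{lem:support}(ii) gives a place $p$ with $n(p;r)>0$. For $r=(0,0,1)$ this proves the first claim.

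If $d$ is large, then $p$ and $r$ agree on lifts of the finitely many characters generating $\cO(Z_0)$. By Lemma~\ref{lem:support}(i), any $(v',k,d)$ occurring in $\spe(\theta_p)$ has $(v'-v,0)\in\sigma$. So $v'=v$.
\end{proof}

\begin{Lemma}\label{lem:edges}
The coefficient of $F$ at the $j$-th lattice point of an edge of length $\ell$ is $\binom{\ell}{j}$. Each vertex of $\Delta$ occurs in exactly one $\vartheta_i$, and each $\vartheta_i$ contains a vertex.
\end{Lemma}

\begin{proof}
Let $v$ be the lattice point, put $r=(v,1,0)$, and let $u_0$ be a general disc in $[r]$. We study $\cA$ near $u_0$ over the line $\{q=s\}$, with coordinate $\lambda$.

If $0<j<\ell$, then $V_0$ has a transversal $A_{\ell-1}$ singularity at $u_0(0)$. Formally, $\cV$ is given there by $g_1g_2=z^\ell+\lambda H$, where $H$ does not involve $g_1,g_2$ and $g_1(u_0)$ has order $j$. A deformation of $u_0$ consists of three data: a deformation of the other coordinates, with $z$ divisible by $s$; a factorization of the Weierstrass polynomial of $z^\ell+\lambda H$ into monic factors of degrees $j$ and $\ell-j$; and a unit. Multiplication of monic polynomials is finite and flat of degree $\binom{\ell}{j}$, and for $\lambda=0$ the polynomial to be factored is $s^\ell$. So $\cA$ is flat over the line at $u_0$, and its special fiber has multiplicity $\binom{\ell}{j}$ along $[r]$. The same holds for $j=0,\ell$, since $(\lambda,b)$ is then smooth at $u_0(0)$.

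The components through $u_0$ have dimension one, so they belong to cycles $\Theta(p)$ with $p$ of bidegree $(1,0)$. Since $v\neq0$, we have $p\neq\gamma$. Along $\Theta(\fd_i)$ our scheme is generically reduced, because the general disc passes only through smooth points of $V_\lambda$ and of $\{b=0\}$. Thus $\sum_in(\fd_i;r)=\binom{\ell}{j}$.

Finally, each component of $\{z=0\}\subset\cZ$ contains a toric divisor of $Z_0$. No other component contains that divisor, since $\{z=0\}$ is smooth at its generic point. By Lemma~\ref{lem:support}(i), the corresponding vertex can only occur in the $\vartheta_i$ of this component.
\end{proof}

\begin{Lemma}\label{lem:gamma}
If the center of $p$ is $o$, then some power of $\theta_p$ is divisible by $\theta_\gamma$.
\end{Lemma}

\begin{proof}
Order places by their values on $\cO(\cZ)$. For any place $p'$, Lemma~\ref{lem:support}(i) shows that $\theta_\gamma\theta_{p'}$ involves only $\theta_{p''+\gamma}$ with $p''\geq p'$. The term $p''=p'$ does occur. For $p'\neq0$, this follows from Lemma~\ref{lem:support}(ii) applied to $r=p'+\gamma$ and $u=\frac{s-\epsilon}{s}\cdot u_r$, where the dot is the grading action. By triangularity, $\theta_\gamma R$ is spanned by those $\theta_r$ with $r(g)\geq\deg g$ for all homogeneous $g$. It suffices to test this inequality on generators. By Lemma~\ref{lem:support}(i), it holds for every term of a high power of $\theta_p$.
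\end{proof}

Next we degenerate $R$ to a face ring. Let $W'\to\cZ$ be a $\CC^*$-equivariant crepant dlt model of $(\cZ,\{tz=0\})$. Let $W\to W'$ be a log resolution which is the blowup of an ideal $\fa\subset\cO(\cZ)$, chosen so that $\fa\cO_W$, the exceptional divisors and $\{tz=0\}$ together have simple normal crossings.

The strata of the divisors on $W$ with $A(E)=0$ index the cones of a complex $\Sigma$ of unimodular simplicial cones. Its integral points are the places, and $p\mapsto p(\fa)$ is linear on each cone. The \emph{center} of a cone is the image of its stratum in $\cZ$. By Lemma~\ref{lem:support}(i), the function $p(\fa)$ defines a decreasing multiplicative filtration of $R$.

\begin{Lemma}\label{lem:gr}
In $\gr R$, the element $\theta_r$ occurs in $\theta_p\theta_{p'}$ if and only if $r=p+p'$ in some cone of $\Sigma$.
\end{Lemma}

\begin{proof}
We may assume $p,p'\neq0$. Let $g_i$ be local equations on $W$ of the divisors through the generic point of the stratum of $r$, and extend them to \'etale coordinates. Write $g_i(u_r)=s^{r_i}e_i(s)$.

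Suppose that $r=p+p'$, so that $r_i=p_i+p_i'$. Replace $g_i(u_r)$ by $s^{p_i}(s-\epsilon)^{p'_i}e_i(s)$, keeping the other coordinates. Then Lemma~\ref{lem:support}(ii) gives $c(p,p';r)>0$.

Conversely, suppose that $c(p,p';r)>0$ and $r(\fa)=p(\fa)+p'(\fa)$. Choose a disc $u$ over a complete discrete valuation ring $\Lambda$, specializing a generic point of $\Theta(p,p')|_{\lambda=1,a_1=0}$ to that of $[r]$. The ideal $\fa\Lambda[[s]]$ is contained in the one generated by $s^{p(\fa)}(s-a_2)^{p'(\fa)}$. The two agree on the closed fiber, so they are equal, and $u$ lifts to $W$. Since $g_i(u)$ divides $b(u)$, it is $s^{p_i}(s-a_2)^{p'_i}$ times a unit. Thus $p$ and $p'$ lie in the cone of $r$, and their sum is $r$.
\end{proof}

It follows that for each cone $\Gamma$, killing the $\theta_p$ with $p\notin\Gamma$ defines a quotient $R_\Gamma$ of $\gr R$, which is a polynomial ring. Moreover, $\gr R$ embeds in the product of the $R_\Gamma$. This product is finite over the subring generated by the rays. Hence $\gr R$ is reduced, and both $\gr R$ and $R$ are finitely generated. By Lemma~\ref{lem:monomials}, $\Sigma$ has a cone of dimension $n+2$. We call cones of dimension $n+1$ \emph{walls}.

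\begin{Lemma}\label{lem:complex}
After an \'etale base change of $C$, the following hold.
\begin{enumerate}
\item[(i)] Every maximal cone has dimension $n+2$ and center $o$.
\item[(ii)] A wall lies in at most two maximal cones, and in only one if its center is not $o$.
\item[(iii)] The maximal cones containing a given cone are connected through walls containing it.
\end{enumerate}
\end{Lemma}

\begin{proof}
The complex $\Sigma$ subdivides the analogous complex of $W'$, and these properties pass to subdivisions. So we work on $W'$.

For a stratum $S$, the ring $H^0(S,\cO_S)$ is a non-negatively graded domain, finite over $\cO(\cZ)$. Its primes over $o$ correspond to the primes over $0\in C$ of its degree zero part. After an \'etale base change, there is just one such prime for every stratum. So the fiber of $S\to\cZ$ over $o$ is connected.

By adjunction, $S$ is a dlt pair with trivial log canonical class. For such a pair, proper over $\cZ$ with connected fiber over $o$, the minimal strata whose images contain $o$ are $\PP^1$-linked \cite[Theorem~4.40]{kollar}. In particular they have the same dimension, and if they are points, they are joined by chains of one-dimensional strata. Taking $S=W'$ gives (i), and arbitrary $S$ gives (iii).

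A complete one-dimensional stratum contains at most two point strata, by adjunction. A non-complete one is finite over $\cZ$, so it has a single point over $o$. This gives (ii).
\end{proof}

We assume that this base change was made at the outset. For a prime divisor $E$ over a torus, let $a(E)$ be one plus the order of an invariant volume form along $E$. Then $a(E)\geq0$, with equality exactly when $E$ is toric.

\begin{Theorem}\label{thm:normal}
The map $\spe$ is injective, $R$ is normal, $y,h\in R$, and $R[1/yh]=\CC[N\oplus\ZZ^2]$. Every prime divisor $E$ of $\spec R$ has $a(E)\leq1$, and $E$ is toric if $y$ vanishes on it.
\end{Theorem}

\begin{proof}
We compare the first two terms of several Hilbert series. Grade everything by $k+d$. For a graded space $L$, put $H_L=\sum_j(\dim L_j)e^{-j\epsilon}$, and expand as $\epsilon\to0^+$ modulo $O(\epsilon^{-n})$.

Let $\tilde R$ be the normalization of $\spe(R)$. By Lemma~\ref{lem:monomials}, its fraction field is $\CC(N\oplus\ZZ^2)$. Let $D$ be the sum of the prime divisors of $\spec\tilde R$ on which $\spe(\theta_p)$ vanishes for every $p$ with center $o$. Let $I$ be its ideal.

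\emph{Every toric divisor of $\spec\tilde R$ lies in $D$.} Such a divisor is a non-zero weight $(w,w',w'')\in M\oplus\ZZ^2$. It is non-negative on $yF$ and $h$, so $(w,w')\in\sigma^\vee$ and $w''\geq0$. If $p$ has center $o$, Lemma~\ref{lem:support}(i) shows that each exponent $(v,k,d)$ of $\spe(\theta_p)$ has $d>0$ and $(v,k)$ in the interior of $\sigma$. The weight is positive on such exponents.

Consequently, the canonical divisor $K=\sum(a(E)-1)E$ satisfies $K+D\geq0$, and $I$ is contained in the graded canonical module $\omega_{\tilde R}$. By duality over a Noether normalization, $H_{\omega_{\tilde R}}(\epsilon)$ agrees with $(-1)^{n+2}H_{\tilde R}(-\epsilon)$ to our precision, since the higher Ext modules are supported in codimension at least two. Hence
\begin{equation}\label{eq:upper}
H_{\tilde R}+H_I=2c_0\,\epsilon^{-n-2}-c_1\,\epsilon^{-n-1}+O(\epsilon^{-n}),
\end{equation}
where $c_0$ is the leading coefficient of $H_{\tilde R}$, $c_1\geq0$, and $c_1=0$ only if $K+D=0$.

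Let $\Sigma_1$ be the union of the maximal cones $\Gamma$ for which the initial ideal of $\ker(\spe)$ maps to zero in $R_\Gamma$. Taking initial terms shows that the $\spe(\theta_p)$ with $p\in\Sigma_1$ are linearly independent. Let $L$ be their span, and let $L^o\subset I$ be the span of those with center $o$. Since $\gr R$ is reduced, $H_L$ has the same leading term as $H_{\spe(R)}$, and hence as $H_{\tilde R}$.

For a cone $\Gamma$ whose rays have degrees $j_i$, put $\vol\Gamma=\prod j_i^{-1}$. The interior points of $\Gamma$ contribute
\[
\prod_i\frac{1}{e^{j_i\epsilon}-1}=\vol\Gamma\cdot\epsilon^{-\dim\Gamma}-\frac12\sum_{\Gamma'\text{ facet of }\Gamma}\vol\Gamma'\cdot\epsilon^{1-\dim\Gamma}+\cdots.
\]
For a wall $\Gamma'\subset\Sigma_1$, let $m(\Gamma')$ be the number of maximal cones of $\Sigma_1$ containing it. Set $m_0(\Gamma')=2$ if its center is $o$, and $m_0(\Gamma')=1$ otherwise. Summing over cones gives
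\begin{equation}\label{eq:lower}
H_L+H_{L^o}=2c_0\,\epsilon^{-n-2}+\sum_{\Gamma'}\big(m_0(\Gamma')-m(\Gamma')\big)\vol\Gamma'\cdot\epsilon^{-n-1}+O(\epsilon^{-n}).
\end{equation}
Now \eqref{eq:lower} is bounded above by \eqref{eq:upper}, while $m\leq m_0$ by Lemma~\ref{lem:complex}(ii). So $K+D=0$, $m=m_0$ on all walls of $\Sigma_1$, and $H_{\tilde R}-H_L=O(\epsilon^{-n})$. By Lemma~\ref{lem:complex}(iii), the second equality forces $\Sigma_1=\Sigma$. Thus $\spe$ is injective. The third equality then says that $R$ is normal in codimension one.

Again by Lemma~\ref{lem:complex}(iii), $\gr R$ is the kernel of the difference map $\bigoplus R_\Gamma\to\bigoplus R_{\Gamma'}$, where $\Gamma$ runs over the maximal cones and $\Gamma'$ over the walls lying in two of them. So $\gr R$ satisfies Serre's condition $S_2$. This condition is open in the flat Rees degeneration of $R$ to $\gr R$ \cite[12.1.6]{ega}. Using the gradings, it follows that $R$ is $S_2$, and so $R=\tilde R$.

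Injectivity gives $\spe(\theta_\gamma)\neq0$, so $y\in R$, and Lemma~\ref{lem:monomials} gives $R[1/yh]$. The equality $K+D=0$ says that $a(E)=0$ for $E$ in $D$ and $a(E)=1$ otherwise. By Lemma~\ref{lem:gamma}, $D$ contains $\{y=0\}$.
\end{proof}

\section{Proof of main theorem}\label{sec:proof}

The assertions about the coefficients of $f$ follow from Lemma~\ref{lem:edges}. To relate $R$ to mutations we use the following description of divisors with $a(E)=1$, which can also be found in \cite{corti}.

\begin{Lemma}\label{lem:val}
A prime divisor $E$ over a torus $\spec\CC[L]$ has $a(E)=1$ if and only if there are $w\in L^\vee$ and an irreducible $g\in\CC[L\cap w^\perp]$ such that
\[
\ord_E(\phi)=\nu_{w,g}(\phi):=\min_i\big(i+\ord_g\phi_i\big).
\]
Here $\phi_i$ is the part of $\phi\in\CC[L]$ of $w$-degree $i$.
\end{Lemma}

\begin{proof}
Let $w$ be the restriction of $\ord_E$ to characters. If $w=0$, then $E$ has a center on the smooth torus, and $a(E)=1$ means that this center is a divisor.

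Otherwise, $E$ is centered on the boundary of the toric variety $\Af^1\times T'$ of the ray through $w$. Choose $g_1,\ldots,g_j\in\cO(T')$ forming regular parameters at the generic point of the center. Adding their divisors to the boundary gives locally a normal crossings pair, for which $E$ has log discrepancy $a(E)-\sum\ord_Eg_i\geq0$. If $a(E)=1$, then $j=1$, $\ord_Eg_1=1$, and $E$ is a log canonical place of this pair. So $\ord_E$ is the monomial valuation $\nu_{w,g_1}$, where $g_1$ may be taken irreducible. The same computation gives the converse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a) and (b)]
We claim that
\begin{equation}\label{eq:claim}
\phi\in U(f),\quad\Delta(\phi)\subset k\Delta\quad\Longrightarrow\quad y^k\phi\in R.
\end{equation}
By normality, it suffices to show that $y^k\phi$ is regular along each component $E$ of $\{yh=0\}$. If $E$ is toric, this follows from $yf\in R$ and $\Delta(f)=\Delta$.

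Otherwise $a(E)=1$ and $\ord_Ey=0$, by Theorem~\ref{thm:normal}. Since $E$ is bihomogeneous, the polynomial $g$ of Lemma~\ref{lem:val} can be taken in $\CC[N]$. So $\ord_E$ restricts to some $\nu_{w,g}$ on $\CC(N)$. If $w=0$, there is nothing to prove.

If $w\neq0$, then $\nu_{w,g}(f)\geq0$ says that $g^{-i}$ divides $f_i$ for all $i<0$. In particular, $g$ divides a face polynomial of $f$. Each edge polynomial of $g$ then divides one of $f$, so its two end coefficients are equal. Hence $g$ is normalized after scaling, and $(w,g)$ is a mutation datum admitted by $f$. It is therefore admitted by $\phi$, which means that $\nu_{w,g}(\phi)\geq0$. This proves \eqref{eq:claim}.

For $k=1$, we conclude that $\phi$ is a linear combination of $1$ and the $\vartheta_i$. If $\phi$ has coefficient $1$ at every vertex of $\Delta$, then each $\vartheta_i$ has coefficient $1$, by Lemma~\ref{lem:edges}. This proves (a).

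In case (b), inversion of adjunction shows that $(\cX,\cD)$ is plt over the generic point of $C$. The general fiber of $\cD$ is normal and ample, hence irreducible. So the places of bidegree $(k,0)$ are given by $\bar p=j\ord_\cD$ with $0\leq j\leq k$. Counting dimensions, the part of $R$ with $d=0$ is $\CC[y,yf]$. Now \eqref{eq:claim} gives $U(f)=\CC[f]$.

Take the parts with $k=0$ of $R[1/y]$ and $R[1/yf]$, graded by $d$. Their Proj's glue to a normal variety $Y$, projective over $\PP^1=\Proj\CC[y,yf]$. The fibers are connected because $R$ is normal, and $\{yh\neq0\}$ is the torus $T$.

A prime divisor of $Y$ comes from a bihomogeneous prime divisor $E$ of $\spec R$, and its valuation is proportional to the restriction of $\ord_E$ to $\CC(N)$. Over $\infty$, the divisor $E$ is toric, so $\omega$ has a simple pole. Elsewhere, $E$ is not toric, since $f$ has a pole along every toric divisor over $T$. The valuation is then some $\nu_{w,g}$, and $\omega$ has order zero. This computes $\dv(\omega)$.

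For the same reason, no divisor over $Y\setminus f^{-1}(\infty)$ is toric, so $\omega$ has no pole along any of them. Thus $Y\setminus f^{-1}(\infty)$ has canonical singularities and trivial canonical sheaf, and so does the general fiber.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Fix $k\geq1$. We show that both $\ct(F^k)$ and the $k$-th coefficient of the regularized quantum period count the same rational curves. For related comparisons see \cite{mandel,johnston}.

\emph{Step 1: a local degree.} Let $\Theta$ be the sum of all the cycles $\Theta(\fd_{i_1},\ldots,\fd_{i_k})$, and let $r=(0,k,0)$. By Theorem~\ref{thm:ring}, $\ct(F^k)$ is the multiplicity of $[r]$ in the restriction of $\Theta$ to the origin of $B$.

Choose a general point $\zeta_0$ of the big torus of $V_0$, and let $\zeta(\lambda)\in V_\lambda$ be the nearby point with the same coordinates $\xi$. Put $u_0=s^k\cdot\zeta_0$. For large $m$, let $\rho$ be the map from $S_m$ to an affine space which lists the coefficients of $s^j$ in $\xi_i(u)$ for $j\geq k\deg\xi_i$. Near $u_0$, the fiber over the origin of $B$ is supported on $[r]$, and $\rho$ is an open embedding on $[r]$. Hence $\Phi=(\rho,\lambda,a)$ is quasi-finite on $\Theta$ at $u_0$, with local degree $\ct(F^k)$.

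\emph{Step 2: polynomial discs.} Let $\cQ$ be the scheme of discs such that, for every homogeneous $g$, the element $g(u)$ is a polynomial of degree at most $k\deg g$, with coefficient $g(\zeta(\lambda))$ in that degree. Then $\cQ$ and $\rho^{-1}(\rho(u_0))$ have the same formal neighborhood at $u_0$. Indeed, let $u$ be a deformation of $u_0$ in this fiber over an Artin ring $\Lambda$. The loop $s^{-k}\cdot u$ deforms the constant loop $\zeta_0$, and its \'etale coordinates $\xi$ lie in $\Lambda[s^{-1}]$. So all its coordinates do, and $u$ is polynomial.

Rescaling $s$ gives positive weights to the non-leading coefficients of the $g(u)$. Over $(\lambda,q)=(0,s^k)$, the only point of $\cQ$ is $u_0$, because on $V_0$ every regular character divides a power of $b$. By the graded Nakayama lemma, $\cQ$ is finite over the space of pairs $(\lambda,q)$ with $\lambda$ near $0$. So $\ct(F^k)$ is the sum of the local degrees of $\Phi$ at the points of $\cQ$ over a general $(\lambda,a)$ near the origin.

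\emph{Step 3: counting.} Such a point $u$ is a quasimap to a smooth fiber $X$. It consists of a map $u'\colon\PP^1\to X$ and simple base points at some of the $a_j$. The remaining $a_j$ form the divisor $u'^*\cD$, and $u'(\infty)$ is the image $\zeta\in X$ of $\zeta(\lambda)$.

The non-free rational curves of anticanonical degree at most $k$ lie in a proper closed subset $X'\subset X$. They include all rational curves of degree one. By generality, $\zeta\notin X'$. There are finitely many possible $u'$, and they do not depend on the positions of the base points. Hence $u'(a_j)\notin X'$ at each base point.

Suppose that $u$ lies on $\Theta$ and has a base point $a_j$. Its germ there is the limit of a family over $\CC[[\epsilon]]$ whose general member meets $\{z=0\}$ only at $s=a_j$, and does so away from the vertex. Blow up $\spec\CC[[\epsilon,s-a_j]]$ until this family lifts to the total space of $K_\cX$. The zero section pulls back to an exceptional divisor. This divisor has intersection number one with the strict transform of $\{\epsilon=0\}$, and zero with the total transform. So the exceptional part of the total transform has anticanonical degree one. Being connected, it gives a rational curve of degree one through $u'(a_j)$, a contradiction.

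Now suppose that $u$ has no base points. Then it passes only through smooth points of $V_\lambda$ and of $\{b=0\}$, so the pullback of $S_m$ to $B$ is smooth at $u$. A general deformation of $u$ crosses the components of $\{b\delta=0\}$ transversally at general points, so this scheme coincides with $\Theta$ near $u$. The map $u'$ is free, so the space of based maps is smooth of dimension $k$ there. By generic smoothness it is \'etale over the space of polynomials $q$ at $u$. The fiber of $\Phi$ is therefore reduced at $u$, and the local degree is one.

We conclude that $\ct(F^k)$ is the number $N_k$ of maps $u'\colon\PP^1\to X$ with $u'(\infty)=\zeta$ and $u'^*\cD=\sum a_j$. In particular, $\ct(F)=N_1=0$, so $f=F$.

\emph{Step 4: localization.} Consider genus zero stable maps to $X\times\PP^1$ of anticanonical degree $k$ on $X$ and degree one on $\PP^1$. Let $\mathcal G$ be the locus of those which have no bubble over $\infty$ and take the value $\zeta$ there. It has virtual dimension $k$. Collapsing bubbles to base points \cite{givental} is a proper map to the fiber of $\cQ$ over $\lambda$. So $q\colon\mathcal G\to\Af^k$ is proper.

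Over a general $q$ there are no bubbles, since a bubble would have degree one and pass through some $u'(a_j)\notin X'$. Hence $q_*[\mathcal G]^{\mathrm{vir}}=N_k[\Af^k]$, and this holds equivariantly for the rescaling of $s$. Let $\hbar$ be the equivariant parameter. The fixed locus of $\mathcal G$ consists of one-pointed stable maps through $\zeta$, attached at $s=0$ to the constant map. The weights on $\Af^k$ are $\hbar,2\hbar,\ldots,k\hbar$. Virtual localization \cite{gp} gives
\[
\sum_{-K_X\cdot\beta=k}\Big\langle\frac{[\mathrm{pt}]}{\hbar(\hbar-\psi)}\Big\rangle_{0,1,\beta}=\frac{N_k}{k!\,\hbar^k},
\]
which is the required equality.
\end{proof}

\section{Remarks on rigidity and compactifications}\label{sec:remarks}

If $\Delta$ is reflexive, part (a) follows at once from the binomial edge condition, because every facet has height one. Part (b) is then close to the construction in \cite{prz17}. But there are only finitely many reflexive polytopes in each dimension, whereas $\PP^2$ already has infinitely many toric degenerations. Once $\Delta$ has a non-zero interior lattice point, the fibers of a general polynomial supported on it have geometric genus at least two. The conclusions of Theorem~\ref{thm:main} then impose strong conditions on the coefficients.

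\begin{Example}
For the smoothing of $\PP(1,1,4)$, Lemma~\ref{lem:edges} shows that $f$ is one of the polynomials $f_c$ of Example~\ref{ex:p114}. Each of (a), (b) and (c) separately forces $c=0$.
\end{Example}

Theorem~\ref{thm:main} also gives an obstruction to smoothing in every dimension. If $\Delta$ supports no polynomial with non-negative integer coefficients and binomial edges satisfying (a), then $\tv(\Delta)$ has no $\QQ$-Gorenstein deformation to a terminal variety.

\begin{Remark}\label{rem:rigid}
Part (a) is the condition $L_\Delta(S_f)=\{f\}$ of \cite{ckpt}, with factors allowed to be powers of irreducible normalized polynomials over $\CC$. That paper also requires factors to have non-negative integer coefficients and the exponents of $f$ to generate $N$, and it defines maximal mutability through the full mutation graph. We do not prove these further conditions.
\end{Remark}

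\begin{Remark}
We do not claim that $Y\setminus f^{-1}(\infty)$ has a crepant resolution, nor that $f$ equals the disc potential of \cite{gm}. The theorem also does not compare the polynomials obtained from different toric degenerations of $X$.
\end{Remark}

\begin{thebibliography}{99}

\bibitem{acgk} M.~Akhtar, T.~Coates, S.~Galkin, A.~Kasprzyk, Minkowski polynomials and mutations, \emph{SIGMA} \textbf{8} (2012), 094.

\bibitem{budur} N.~Budur, Loops and mirrors, arXiv:2611.14110.

\bibitem{cps} M.~Carl, M.~Pumperla, B.~Siebert, A tropical view on Landau--Ginzburg models, arXiv:2205.07753.

\bibitem{ccggk} T.~Coates, A.~Corti, S.~Galkin, V.~Golyshev, A.~Kasprzyk, Mirror symmetry and Fano manifolds, in \emph{European Congress of Mathematics}, EMS, 2013, 285--300.

\bibitem{ckpt} T.~Coates, A.~Kasprzyk, G.~Pitton, K.~Tveiten, Maximally mutable Laurent polynomials, arXiv:2107.14253.

\bibitem{corti} A.~Corti, Cluster varieties and toric specializations of Fano varieties, arXiv:2304.04141.

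\bibitem{chp} A.~Corti, P.~Hacking, A.~Petracci, Smoothing Gorenstein toric Fano 3-folds, arXiv:2412.06500.

\bibitem{dl} J.~Denef, F.~Loeser, Germs of arcs on singular algebraic varieties and motivic integration, \emph{Invent. Math.} \textbf{135} (1999), 201--232.

\bibitem{drinfeld} V.~Drinfeld, On the Grinberg--Kazhdan formal arc theorem, arXiv:math/0203263.

\bibitem{elm} L.~Ein, R.~Lazarsfeld, M.~Musta\c{t}\u{a}, Contact loci in arc spaces, \emph{Compos. Math.} \textbf{140} (2004), 1229--1244.

\bibitem{filip} M.~Filip, Laurent polynomials and deformations of non-isolated Gorenstein toric singularities, arXiv:2504.04486.

\bibitem{fulton} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{gm} S.~Galkin, G.~Mikhalkin, Singular symplectic spaces and holomorphic membranes, arXiv:2203.10043.

\bibitem{givental} A.~Givental, Equivariant Gromov--Witten invariants, \emph{Int. Math. Res. Not.} (1996), no.~13, 613--663.

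\bibitem{gp} T.~Graber, R.~Pandharipande, Localization of virtual classes, \emph{Invent. Math.} \textbf{135} (1999), 487--518.

\bibitem{gs} M.~Gross, B.~Siebert, Intrinsic mirror symmetry, arXiv:1909.07649.

\bibitem{ega} A.~Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique IV$_3$, \emph{Publ. Math. IH\'ES} \textbf{28} (1966).

\bibitem{ilten} N.O.~Ilten, Mutations of Laurent polynomials and flat families with toric fibers, \emph{SIGMA} \textbf{8} (2012), 047.

\bibitem{johnston} S.~Johnston, Quantum periods, toric degenerations and intrinsic mirror symmetry, arXiv:2501.01408.

\bibitem{kp} A.~Kasprzyk, V.~Przyjalkowski, Laurent polynomials in mirror symmetry: why and how?, arXiv:2112.15339.

\bibitem{kawakita} M.~Kawakita, Inversion of adjunction on log canonicity, \emph{Invent. Math.} \textbf{167} (2007), 129--133.

\bibitem{kawamata} Y.~Kawamata, On effective non-vanishing and base-point-freeness, \emph{Asian J. Math.} \textbf{4} (2000), 173--181.

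\bibitem{ky} S.~Keel, T.Y.~Yu, The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus, arXiv:1908.09861.

\bibitem{kollar} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem{km} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{mandel} T.~Mandel, Fano mirror periods from the Frobenius structure conjecture, arXiv:1903.12014.

\bibitem{mv} I.~Mirkovi\'c, K.~Vilonen, Geometric Langlands duality and representations of algebraic groups over commutative rings, \emph{Ann. of Math.} \textbf{166} (2007), 95--143.

\bibitem{prz13} V.~Przyjalkowski, Weak Landau--Ginzburg models of smooth Fano threefolds, \emph{Izv. Math.} \textbf{77} (2013), 772--794.

\bibitem{prz17} V.~Przyjalkowski, Calabi--Yau compactifications of toric Landau--Ginzburg models for smooth Fano threefolds, \emph{Sb. Math.} \textbf{208} (2017), 992--1013.

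\bibitem{shokurov} V.V.~Shokurov, Smoothness of the general anticanonical divisor on a Fano 3-fold, \emph{Math. USSR Izv.} \textbf{14} (1980), 395--405.

\bibitem{tonkonog} D.~Tonkonog, String topology with gravitational descendants, and periods of Landau--Ginzburg potentials, arXiv:1801.06921.

\end{thebibliography}

\end{document}
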